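\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,geometry,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}

\newcommand\BR{\mathbb{R}}
\newcommand\BM{\mathbb{M}}
\newcommand\BH{\mathbb{H}}
\newcommand\CH{\mathcal{H}}
\newcommand\CL{\mathcal{L}}
\newcommand\CR{\mathcal{R}}
\newcommand\CG{\mathcal{G}}
\newcommand\CD{\mathcal{D}}
\newcommand\bB{\mathbf{B}}
\newcommand\be{\mathbf{e}}
\newcommand\bp{\mathbf{p}}
\newcommand\sB{\mathsf{B}}
\newcommand\sG{\mathsf{G}}
\newcommand\sY{\mathsf{Y}}
\newcommand\pl{\partial}
\newcommand\vph{\varphi}
\newcommand\eps{\varepsilon}
\newcommand\Gm{\Gamma}
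\newcommand\Om{\Omega}
\newcommand\Sm{\Sigma}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{graph}

\title[Calibrated currents with singular $C^1$ boundaries]{Uniqueness in the Plateau problem for calibrated currents with singular $C^1$ boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compactly supported integral current calibrated by a H\"older continuous form is the only solution of its oriented Plateau problem, provided that its boundary is $C^1$ outside a closed null set. The boundary may be disconnected, may have corners and self-intersections, and may carry arbitrary multiplicities. Dimler and Lee proved uniqueness for connected embedded $C^{3,\alpha}$ boundaries of multiplicity one. The main step is a unique continuation theorem for many-sheeted area-minimizing currents at a $C^1$ boundary. It also shows that a calibrated current is regular on a dense open subset of such a boundary, in every dimension and codimension.
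\end{abstract}

\maketitle

\section{\textbf{Introduction}}

By the work of Federer and Fleming \cite{FF60}, every compactly supported integral cycle in $\BR^n$ bounds an integral current of least mass. The minimizer need not be unique, and a single smooth curve can bound a continuum of them \cite{Mor76}. Uniqueness does hold for generic boundaries. This was discovered by Morgan \cite{Mor78,Mor82} and proved in all dimensions and codimensions by Caldini, Marchese, Merlo, and Steinbr\"uchel \cite{CMMS}.

For an individual boundary, Dimler and Lee \cite[Theorem 1.2]{DL} found a geometric criterion. A compactly supported, smoothly calibrated integral current $T$ is the unique minimizer if $\pl T=[[\Gm]]$, where $\Gm$ is a closed, connected, embedded $C^{3,\alpha}$ submanifold. The conditions on $\Gm$ come from the boundary regularity theory of De Lellis, De Philippis, Hirsch, and Massaccesi \cite{DDHM}. They exclude annuli, polygonal boundaries, and the current $2T$. Disconnected boundaries are discussed in \cite[Section 4.2.1]{DL} under an additional hypothesis on the regular set, and rough boundaries are treated in \cite[Theorem A.1]{DL} when $T$ extends across $\pl T$ as a minimizer. We replace these conditions by the following one, which concerns only the set $\spt\pl T$.

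\begin{assump}\label{A1}
Let $1\le k\le n-1$. The set $E\subset\BR^n$ is covered by countably many embedded $(k-1)$-dimensional $C^1$ submanifolds together with countably many compact $\CH^{k-1}$-null sets.
\end{assump}

Our main theorem follows from the more general Proposition \ref{main}.

\begin{thm}[Uniqueness in the Oriented Plateau Problem]\label{UOPP}
Let $\vph$ be a locally H\"older continuous calibration on $\BR^n$. Let $T$ be a compactly supported integral $k$-current calibrated by $\vph$, and suppose that $\spt\pl T$ satisfies Assumption \ref{A1}. If $T'$ is a compactly supported integral $k$-current with $\pl T'=\pl T$ and $\BM(T')\le\BM(T)$, then $T'=T$.
\end{thm}

\begin{rmk}
The theorem applies whenever $\pl T$ is a $C^1$ singular cycle, that is, a finite integer combination of images of simplices under arbitrary $C^1$ maps. Indeed, the faces and the critical set of such a map have compact null image by the area formula, and elsewhere the map is locally an embedding. Thus all immersed, polyhedral, and piecewise $C^1$ boundaries are allowed, with any multiplicities and any number of components.
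\end{rmk}

To our knowledge, the existing boundary regularity theory does not reach $C^1$ boundaries. In codimension one, the theorems of Hardt and Simon \cite{HS79} and White \cite{Whi83} require $\Gm\in C^{1,\alpha}$. So does Bourni's extension \cite{Bou16} of Allard's theorem \cite{All75} on points of density $\frac12$. In higher codimension, regular points are known to be dense when $\Gm\in C^{3,\alpha}$, by \cite{DDHM} for multiplicity one and by Fleschler and Resende \cite{FR} for arbitrary multiplicity. Most of this paper is devoted to the following substitute.

\begin{thm}[Boundary Regularity]\label{BR}
Let $\vph$ be a locally H\"older continuous calibration on an open set $U\subset\BR^n$, and let $S$ be a locally integral $k$-current in $U$ calibrated by $\vph$. Suppose that $\pl S=Q[[\Gm]]$, where $Q\ge1$ and $\Gm$ is an oriented $C^1$ submanifold that is closed in $U$. Then, near each point of a dense relatively open subset of $\Gm$,
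\[
S=(Q+m)[[\Sm^+]]+m[[\Sm^-]],
\]
where $m\ge0$ is an integer and $\Sm^\pm$ are the two halves into which $\Gm$ divides an oriented embedded $C^1$ disk of dimension $k$.
\end{thm}

As in \cite{Mor82,DL}, the underlying principle is uniqueness in the Cauchy problem. Dimler and Lee observed that the calibration determines the tangent plane along $\Gm$, so that competing minimizers have the same Cauchy data. Two difficulties arise in our setting. First, the current may have many sheets, with branch points accumulating on $\Gm$. Second, even for two smooth sheets, the coefficients of the equation for their difference are merely continuous up to $\Gm$, and unique continuation can fail for such coefficients \cite{Pl63}.

We therefore study the \emph{separation} $s$, which is the diameter of the fibers of $\spt S$ over a $k$-plane. Let $t$ be the distance to the boundary. A compactness argument produces an open piece of $\Gm$ along which $s=o(t)$. The first-order system imposed by the calibration makes a power of $s$ less than one almost subharmonic, and this gives $s=O(t^{1+\beta})$. Finally, we show that every area-minimizing current with this decay has $s\equiv0$. For the last two steps we fit exact minimal graphs to the average of the sheets. All the elliptic estimates take place away from $\Gm$, which is why $C^1$ regularity suffices.

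Several of these ideas have predecessors. The fitted graphs play the role of Almgren's center manifold \cite{Alm,DS16}. Brena and Decio \cite{BD} proved interior unique continuation for an area-minimizing current relative to a given minimal surface, and Brena, De Lellis, and Franceschini \cite{BDF} approximate stationary varifolds by minimal graphs. Carleman estimates for multivalued graphs appear in the work of Rivi\`ere and Tian \cite{RT09}, and Halavati and Spolaor \cite{HaS} derive such estimates from inner and outer variations. The subharmonicity of small powers of solutions to first-order systems goes back to Stein and Weiss \cite{SW60}. For K\"ahler calibrations, uniqueness is a known consequence of the structure theory of holomorphic chains; see \cite{Ale97}.

Section 2 collects notation and the results that we quote. Section 3 proves the unique continuation theorem, which does not involve a calibration. Section 4 proves Theorems \ref{BR} and \ref{UOPP} and discusses their hypotheses. Appendix A shows that Assumption \ref{A1} can be dropped for smooth calibrations in codimension one.

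\section{\textbf{Preliminaries}}

We write $z=(x,y)\in\BR^k\times\BR^{n-k}$, $x=(x',x_k)$, and $\bp(z)=x$. Balls in $\BR^k$ and $\BR^n$ are denoted by $B_r(x)$ and $\bB_r(z)$. For linear and multilinear maps, $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ is the operator norm. Our references for currents are \cite{Fed69,Sim83}.

\subsection{Minimal surface system}
For an $(n-k)\times k$ matrix $Y$, let $F(Y)=\sqrt{\det(I+Y^TY)}$. The \emph{minimal surface system} (MSS) is $\dv DF(Dv)=0$. We put
\[
[v]:=\|Dv\|_{C^{2,1/2}}
\]
and let $\eps_0>0$ be a small constant depending only on $n$. If $[v]\le\eps_0$, the linearized operator $\dv(D^2F(Dv)D\,\cdot\,)$ is formally self-adjoint and strongly elliptic. Its Dirichlet problem on a smooth bounded domain is then uniquely solvable, with Schauder and $W^{2,q}$ estimates that are uniform in $v$; see \cite{GM12}. Solutions of the MSS with $[v]\le\eps_0$ are analytic and satisfy interior estimates of every order.

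\subsection{Integral currents}
Let $R$ be a locally integer rectifiable $k$-current in an open set $U$. Then $\pl R$ is locally an integral flat chain, so the following hold even if $\pl R$ has infinite mass.
\begin{itemize}
\item \emph{Support theorem} \cite[4.1.20]{Fed69}. If $\CH^{k-1}(\spt\pl R)=0$, then $\pl R=0$.
\item \emph{Constancy theorem} \cite[4.1.31]{Fed69}. If $\spt\pl R$ lies in a connected oriented $(k-1)$-dimensional $C^1$ submanifold $\Gm$ that is closed in $U$, then $\pl R$ is an integer multiple of $[[\Gm]]$.
\end{itemize}
We also use the constancy theorem for $k$-cycles supported in $k$-manifolds. For a rectifiable current $S$, let $P=P(z)$ be the orthogonal projection onto the approximate tangent plane. For an ambient vector field $X$ and an ambient function $f$, we write $\dv_SX=\tr(P\,DX)$ and $\Delta_Sf=\tr(P\,D^2f)$.

\subsection{Area-minimizing integral currents}
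We call $S$ \emph{area-minimizing} in $U$ if its mass cannot be decreased by adding the boundary of an integral current compactly supported in $U$. Its restriction to a convex set compactly contained in $U$ is then area-minimizing in $\BR^n$, by nearest point projection.

Away from $\spt\pl S$, such a current is stationary. Suppose that $z\in\spt S$, $r\le1$, and $\bB_r(z)\subset U\setminus\spt\pl S$. The monotonicity formula \cite[\S\S17--18]{Sim83} gives $\|S\|(\bB_r(z))\ge\omega_kr^k$ and the mean value inequality
\begin{equation}\label{mv}
f(z)\le C(k,\lambda)\,r^{-k}\int_{\bB_r(z)}f\,d\|S\|\qquad\text{if }f\in C^2,\ f\ge0,\ \Delta_Sf\ge-\lambda f.
\end{equation}
We quote two theorems of Almgren \cite{Alm}; see also \cite{DS14,DS16}.

\begin{thm}[Interior Regularity]\label{almgren}
If $S$ is area-minimizing in $U$, then $\spt S\setminus\spt\pl S$ is an embedded analytic submanifold outside a relatively closed set $\sing(S)$ of Hausdorff dimension at most $k-2$. This set is empty if $k=1$.
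\end{thm}

\begin{thm}[{Strong Approximation, \cite[Theorem 2.4]{DS14}}]\label{strong}
There are $C,\eps_1>0$ and $\gamma_1\in(0,1]$, depending on $n$ and $Q$, with the following property. Let $S$ be area-minimizing in $B_{4r}\times\BR^{n-k}$, with bounded support, no boundary in this cylinder, and $\bp_\#S=Q[[B_{4r}]]$. Suppose that its excess $\mathbf E=\|S\|(B_{4r}\times\BR^{n-k})/|B_{4r}|-Q$ is less than $\eps_1$. Then $S$ agrees over a closed set $K\subset B_r$ with the graph of a $Q$-valued function $f$ on $B_r$ such that $\operatorname{Lip}f\le C\mathbf E^{\gamma_1}$ and
\[
|B_r\setminus K|+\Big|\|S\|(B_r\times\BR^{n-k})-Q|B_r|-\frac12\int_{B_r}|Df|^2\,dx\Big|\le C\mathbf E^{1+\gamma_1}r^k.
\]
\end{thm}

Expanding the area of the graph over $K$ shows that the mass of $S$ over $B_r\setminus K$ is at most $C\mathbf E^{1+\gamma_1}r^k$. Over $K$ the tilt is at most $C\mathbf E^{\gamma_1}$. Therefore
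\begin{equation}\label{quartic}
\int_{B_r\times\BR^{n-k}}|\vec S-e_1\wedge\dots\wedge e_k|^4\,d\|S\|\le C\mathbf E^{1+\gamma_1}r^k.
\end{equation}

At a $C^1$ boundary, the error term in the monotonicity formula is a singular integral. This is enough for a density bound at almost every point.

\begin{lem}\label{density}
Let $k\ge2$, and let $S$ be area-minimizing in $U$ with $\pl S=Q[[\Gm]]$ and $\Gm\in C^1$. Then $\limsup_{r\to0}r^{-k}\|S\|(\bB_r(q))<\infty$ for $\CH^{k-1}$-a.e.\ $q\in\Gm$.
\end{lem}

\begin{proof}
Push $S$ forward by $z\mapsto z+\lambda X(z)$, where $X$ has compact support, and restore the boundary by adding the strip swept out by $Q[[\Gm]]$. Minimality gives $|\int\dv_SX\,d\|S\||\le Q\int_\Gm|X\wedge\vec\Gm|\,d\CH^{k-1}$. Hence the first variation is $\int_\Gm X\cdot\mathbf n\,d\CH^{k-1}$, with $\mathbf n\perp\Gm$ and $|\mathbf n|\le Q$. Taking $X=(\max\{|z-q|,r\}^{-k}-R^{-k})_+(z-q)$, we obtain, for almost all small $r<R$,
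\begin{equation}\label{mono}
\frac{\|S\|(\bB_r(q))}{r^k}+\int_{\bB_R(q)\setminus\bB_r(q)}\frac{|P^\perp(z-q)|^2}{|z-q|^{k+2}}\,d\|S\|
=\frac{\|S\|(\bB_R(q))}{R^k}+\frac1k\int_\Gm X\cdot\mathbf n\,d\CH^{k-1}.
\end{equation}
Up to a bounded term, the last integral is the truncated Riesz transform
\[
\int_{\Gm\cap\bB_R(q)\setminus\bB_r(q)}\frac{(z-q)\cdot\mathbf n(z)}{|z-q|^k}\,d\CH^{k-1}(z).
\]
The maximal truncated Riesz transform is bounded on $L^2$ of a Lipschitz graph \cite[Chapter 20]{Mat95}. So this expression is bounded in $r$ for almost every $q$.
\end{proof}

\subsection{Calibrated integral currents}
A \emph{calibration} is a continuous $k$-form $\vph$ of comass at most one with $d\vph=0$ in the sense of distributions. A locally integer rectifiable current $S$ is \emph{calibrated} by $\vph$ if $\vph(\vec S)=1$ holds $\|S\|$-a.e. By mollification, $\vph$ vanishes on boundaries of compactly supported integral currents. Thus calibrated currents are area-minimizing \cite{HL82}. If $S$ and $S'$ are calibrated by $\vph$, then so is $S+S'$, and $\|S+S'\|=\|S\|+\|S'\|$.

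Suppose that $S_j$ is calibrated by $\vph_j$, that $\vph_j\to\vph$ locally uniformly, and that the masses of $S_j$ and $\pl S_j$ are locally bounded. A subsequence converges to a locally integral current $S$. For continuous compactly supported $f\ge0$,
\[
\lim\int f\,d\|S_j\|=\lim S_j(f\vph_j)=S(f\vph)\le\int f\,d\|S\|\le\liminf\int f\,d\|S_j\|.
\]
Hence $S$ is calibrated by $\vph$ and $\|S_j\|\to\|S\|$.

\section{\textbf{Unique continuation from Cauchy data}}

Throughout this section $k\ge2$ and $Q\ge1$.

\begin{defn}
A \emph{$Q$-sheeted minimizer} over an open set $\Om\subset\BR^k$ is an area-minimizing locally integral $k$-cycle $S$ in $\Om\times\BR^{n-k}$ with bounded support and $\bp_\#S=Q[[\Om]]$. Its \emph{separation} is the upper semicontinuous function
\[
s(x):=\diam\{y:(x,y)\in\spt S\}.
\]
Integrals with no measure displayed are taken with respect to $\|S\|$. For $A\subset\Om$ and a function $f$ on $\spt S$, the symbols $\int_Af$ and $\sup_Af$ refer to $\spt S\cap\bp^{-1}(A)$.
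\end{defn}

The next assumption says that all the sheets of $S$ have the Cauchy data of a single $C^1$ function.

\begin{assump}\label{A2}
Let $g\in C^1(\BR^{k-1})$ and $u\in C^1(\BR^k;\BR^{n-k})$ satisfy $g(0)=0$, $Dg(0)=0$, and $Du(0)=0$. Put $\Om=\{x\in B_1:x_k>g(x')\}$ and $t(x)=\dist(x,\gr g)$. The current $S$ is a $Q$-sheeted minimizer over $\Om$, and:
\begin{enumerate}
\item $|y-u(x)|=o(t(x))$ on $\spt S$, uniformly as $t(x)\to0$;
\item $\|S\|(B_{t(x)/2}(x)\times\BR^{n-k})\le Ct(x)^k$ for all $x\in\Om\cap B_{1/2}$.
\end{enumerate}
\end{assump}

\begin{thm}[Unique Continuation from Cauchy Data]\label{UCP}
Suppose that Assumption \ref{A2} holds and that $s\le Ct^{1+\beta}$ near $0$ for some $\beta>0$. Then, over a neighborhood of $0$ in $\Om$, we have $S=Q[[\gr v]]$ for a solution $v$ of the MSS. Moreover, $v$ is $C^1$ up to $\gr g$, where $v=u$ and $Dv=Du$.
\end{thm}

\subsection{Currents near a minimal graph}\label{near}
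Let $K\subset\BR^k$ be bounded, open, and convex. Let $v$ solve the MSS on $K$ with $[v]\le\eps_0$, let $M=\gr v$, and let $S$ be a $Q$-sheeted minimizer over $K$. We put $w(x,y)=y-v(x)$ and assume that
\[
|w|\le H\le\eps_0\quad\text{on }\spt S.
\]
We work only over points at distance more than $10H$ from $\pl K$. There the nearest point projection $\pi$ onto $M$ is smooth near $\spt S$. Set
\[
N=z-\pi(z),\qquad d=|N|,\qquad\bar x=\bp(\pi(z)),\qquad\be=1-\langle\vec S,\vec M\circ\pi\rangle=\tfrac12|\vec S-\vec M\circ\pi|^2.
\]
Then $d\le|w|\le2d$ and $|x-\bar x|\le d$. Functions and tensors on $M$ are always evaluated at $\pi(z)$.

Let $\Pi$ be the projection onto $TM$, let $\mathrm{II}$ be the second fundamental form, and let $A_N=\langle\mathrm{II},N\rangle$ be the shape operator. We have $|\mathrm{II}|+|\nabla\mathrm{II}|\le C\eps_0$, $\tr A_N=0$, and $D\pi=(I-A_N)^{-1}\Pi$. Define
\[
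\sB=\Pi^\perp P\,\Pi,\qquad\sG=\Pi P^\perp\Pi.
\]
The eigenvalues of $\sG$ on $TM$ are the squared sines of the principal angles between $P$ and $\Pi$. In particular $(1-\be)^2=\det(I-\sG)$, and
\begin{equation}\label{alg}
\sB^T\sB=\sG-\sG^2,\qquad\tfrac12|P-\Pi|^2=\tr\sG=2\be+O(\be^2),\qquad|PN|^2\le d^2\|\sG\|.
\end{equation}
From $DN=I-D\pi$ and $\tr A_N=0$ we get
\begin{equation}\label{divN}
\dv_SN=\tr\sG+\tr(\sG A_N)+O(|A_N|^2).
\end{equation}
The linear homotopy from $\bp$ to $\bp\circ\pi$ shows that $\pi_\#S=Q[[M]]$. Thus, for functions $f$ on $M$,
\begin{equation}\label{degree}
Q\int_Mf\,d\CH^k=\int f\,\frac{1-\be}{\det(I-A_N)},\qquad\det(I-A_N)=1+O(d^2).
\end{equation}

We also need the average of the sheets. Let $J=\langle\vec S,e_1\wedge\dots\wedge e_k\rangle$. For almost every $x$, the slice $\langle S,\bp,x\rangle$ is a finite sum of points with integer weights. The weights have the sign of $J$ and add up to $Q$. Put $\bar w(x)=Q^{-1}\langle S,\bp,x\rangle(w)$.

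Call a point \emph{good} if $\be\le\eps_0$. At a good point the tangent plane is the positively oriented graph of a matrix $\sY$, with $J=1/F(\sY)\ge\frac12$ and $|\sY-Dv(x)|^2\le C(\be+d^2)$. Let $\zeta(x)$ be a compactly supported $C^1$ matrix field. Applying $\pl S=0$ to the form $\sum_{\sigma,i}\zeta_{\sigma i}w^\sigma\,\iota_{e_i}(dx_1\wedge\dots\wedge dx_k)$ gives
\begin{equation}\label{lin}
\int_{\rm good}\langle\zeta,\sY-Dv\rangle J=-Q\int\bar w\cdot\dv\zeta\,dx+O\Big(\int|\zeta|\,\be\Big).
\end{equation}

\begin{lem}\label{local}
If $B_{2r}(x_0)\subset K$, $r\le1$, and $H\le\eps_0r$, then
\[
\sup_{B_r(x_0)}|w|^2+r^{2-k}\int_{B_r(x_0)}\be\le Cr^{-k}\int_{B_{2r}(x_0)}|w|^2.
\]
\end{lem}

\begin{proof}
By \eqref{divN}, $\frac12\Delta_Sd^2=\dv_SN\ge\frac12\tr\sG-Cd^2$. The bound on the supremum follows from \eqref{mv}. Testing stationarity with $\chi(\bar x)^2N$, for a cutoff function $\chi$, and using \eqref{alg}, we also get
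\begin{equation}\label{tilt}
\int_{B_{7r/4}(x_0)}\tr\sG\le Cr^{-2}\int_{B_{2r}(x_0)}|w|^2.
\end{equation}

Now let $0\le\chi\le1$ equal one on $B_{5r/4}(x_0)$ and vanish outside $B_{3r/2}(x_0)$. Put $f(z)=z-\chi(\bar x)N$. Then $Df=\Pi+(1-\chi)\Pi^\perp+Z$, where $|Z|\le Cd/r$ and $|\tr(\Pi Z)|\le Cd^2/r^2$. Expand the squared Jacobian of $f$ along $P$ in powers of $Z$. The constant term is at most one. The linear term depends smoothly on $P$ and equals $2\tr(\Pi Z)$ when $P=\Pi$. Hence the Jacobian is at most $1+C(\tr\sG+r^{-2}d^2)$.

Over $\{\chi=1\}$ we have $f_\#S=Q[[M]]$. By \eqref{degree}, the mass of this part is at most $\int_{\{\chi(\bar x)=1\}}(1-\be+Cd^2)$. Comparing the masses of $S$ and $f_\#S$ therefore gives
\[
\int_{\{\chi(\bar x)=1\}}\be\le C\int_{B_{7r/4}(x_0)}(\tr\sG+r^{-2}d^2),
\]
and \eqref{tilt} finishes the proof.
\end{proof}

We next show that the nonlinear errors have order higher than two, and that $M$ can be moved toward the average of the sheets. Fix a smooth bounded convex domain $K_0\ni0$ and a number $\Lambda\ge1$.

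\begin{lem}\label{step}
There are $\kappa_0\ge1$ and $\gamma_0\in(0,1]$ depending on $n,Q$, and $\delta_0>0$ depending also on $K_0,\Lambda$, with the following property. In the setting above, suppose that
\[
K=rK_0,\quad\delta\le r\le2,\quad\delta\le\delta_0,\quad H\le\delta^{\kappa_0},\quad[v]\le\tfrac34\eps_0,\quad\BM(S)\le\Lambda.
\]
Put $K'=(r-\delta/2)K_0$. Then:
\begin{enumerate}
\item $\int_{K'}(\be^2+d\be+d^3)\le\delta^{-\kappa_0}H^{2+\gamma_0}$.
\item There is a solution $v'$ of the MSS on $K'$ such that, with $w'=y-v'(x)$,
\begin{align*}
[v'-v]&\le\delta^{-\kappa_0}H,&\sup_{K'}|w'|&\le\delta^{-\kappa_0}\big(\sup_Ks+H^{3/2}\big),\\
\|\bar w'\|_{L^1(K')}&\le\delta^{-\kappa_0}H^2,&\int_{K'}(|w'|-s)_+^2&\le\delta^{-\kappa_0}H^3.
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
Write $a\lesssim b$ if $a\le C\delta^{-l}b$, where $C=C(n,Q,K_0,\Lambda)$ and $l=l(n,Q)$. We choose $\kappa_0$ large and $\delta_0$ small at the end. Let $K_i=(r-i\delta/10)K_0$ for $1\le i\le5$, so that $K_5=K'$. By Lemma \ref{local}, $\int_{K_1}\be\le m_1:=C\delta^{-2}H^2$.

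(1) Let $\mu$ be the image of the measure $\be\,\|S\|\llcorner\bp^{-1}(K_1)$ under $z\mapsto\bar x$, and put $\lambda=m_1^{2/(k+2)}$. Let $\mathcal X$ be the set of $x\in K_3$ such that $\mu(B_\sigma(x))>\lambda\sigma^k$ for some $\sigma$. Every such $\sigma$ is less than $\sqrt\lambda$, which is much smaller than $\delta$. For each $x\in\mathcal X$, choose such a radius that exceeds half of the supremum of these radii. Vitali's lemma gives balls $B_{r_i}(x_i)$ with
\[
\mathcal X\subset\bigcup_iB_{5r_i}(x_i),\qquad\sum_ir_i^k\le\frac{m_1}\lambda,\qquad\mu(B_{80r_i}(x_i))\le C\lambda r_i^k,\qquad r_i^2\le\lambda.
\]

Let $p_i=(x_i,v(x_i))$ and $\Pi_i=\Pi(p_i)$. For $z\in\spt S\cap\bB_{c\delta}(p_i)$, we have $\Pi_i(z-p_i)=\Pi_i(\pi(z)-p_i)+(\Pi_i-\Pi)N$. Hence
\[
\tfrac12|\bar x-x_i|\le|\Pi_i(z-p_i)|\le2|\bar x-x_i|,
\]
and the same holds along the segment from $z$ to $\pi(z)$. Thus $S\llcorner\bB_{c\delta}(p_i)$ has no boundary in the cylinder of radius $40r_i$ over $T_{p_i}M$, and it projects onto the base with multiplicity $Q$.

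By \eqref{degree}, its mass in that cylinder is at most $Cr_i^k$. Since $|\vec M-\vec M(p_i)|\le Cr_i$ there, its excess is at most $C(\lambda+r_i^2)\le C\lambda$. Now \eqref{quartic} gives
\[
\int_{\{\bar x\in B_{5r_i}(x_i)\}}\be^2\le C\lambda^{1+\gamma_1}r_i^k.
\]
At almost every $z$ with $\bar x\in K_3\setminus\mathcal X$ we have $\be\le C\lambda$, by Lebesgue differentiation and the lower density bound. Summing, we find $\int_{K'}\be^2\le C\lambda^{\gamma_1}m_1$. Also $\int_{K'}(d\be+d^3)\lesssim H^3$. This proves (1) with $\gamma_0=4\gamma_1/(k+2)$.

(2) Let $\CL$ be the linearized operator at $v$, and let $\eta\in C_c^\infty(K_1;\BR^{n-k})$. At good points,
\[
\dv_S(0,\eta)=\langle DF(\sY),D\eta\rangle J=\langle DF(Dv)+D^2F(Dv)(\sY-Dv),D\eta\rangle J+O\big((\be+d^2)|D\eta|\big).
\]
The points over $K_1$ that are not good have mass $\lesssim H^2$. Moreover,
\[
\int\langle DF(Dv),D\eta\rangle J=Q\int\langle DF(Dv),D\eta\rangle\,dx=0.
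\]
So stationarity and \eqref{lin} give $|\int\bar w\cdot\CL\eta\,dx|\lesssim H^2\sup|D\eta|$.

The operator $\CL$ is an isomorphism from $(W^{2,2k}\cap W_0^{1,2k})(K_1)\subset C^1$ onto $L^{2k}(K_1)$. By duality, $\bar w=f_0+f_1$ on $K_1$, where $\CL f_0=0$ in distributions and $\|f_1\|_{L^1}\lesssim H^2$. Here and below, the elliptic constants are bounded by powers of $\delta^{-1}$, as one sees by scaling to $K_0$. Since $\|\bar w\|_{L^1}\le\Lambda H$, interior estimates give $\|f_0\|_{C^{3,1/2}(K_2)}\lesssim H$.

Thus $v+f_0$ solves the MSS up to an error $\lesssim H^2$ in $C^{1,1/2}(K_2)$. The contraction principle, applied with the Dirichlet inverse of $\CL$ on $K_2$, yields an exact solution $v'=v+f_0+f_2$ with $\|f_2\|_{C^{3,1/2}(K_2)}\lesssim H^2$. Over $K_2$ we then have $[v'-v]+|w'|\lesssim H$ and $\|\bar w'\|_{L^1}=\|f_1-f_2\|_{L^1}\lesssim H^2$.

Let $\mathcal Z\subset K_2$ consist of the points whose slice is undefined or contains a point that is not good. The area formula gives $|\mathcal Z|\lesssim H^2$. Since $\int_{\mathcal Z}J=Q|\mathcal Z|$ and $J\ge\frac12$ at good points, the mass of $S$ over $\mathcal Z$ is also $\lesssim H^2$. For $x\notin\mathcal Z$, the average $\bar w'(x)$ is a convex combination of values of $w'$ on the fiber, so $|w'|\le s+|\bar w'|$ on that fiber. It follows that
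\[
\int_{K_2}(|w'|-s)_+\lesssim H^2,\qquad\text{and hence}\qquad\int_{K_2}(|w'|-s)_+^2\lesssim H^3.
\]
The bound for $\sup_{K'}|w'|$ now follows from Lemma \ref{local} applied to $v'$.
\end{proof}

Iteration produces a minimal graph whose distance from $S$ is controlled by the separation alone.

\begin{prop}[Fitting a Minimal Graph]\label{fit}
There are $\kappa,\gamma>0$ depending on $n,Q$, and $\eps_2>0$ depending also on $K_0,\Lambda$, with the following property. Let $\eps\le\eps_2$, $0<h\le\eps^2$, and $0<\rho\le1$. Let $S$ be a $Q$-sheeted minimizer over $(\rho+\eps^{1/\kappa})K_0$ with $\BM(S)\le\Lambda$. Suppose that $|y-\ell(x)|\le\eps$ on $\spt S$, where $\ell$ is affine and $|D\ell|\le\eps_0/2$, and that
\begin{equation}\label{fithyp}
s\le\max\{h,\delta^{2\kappa}\}\quad\text{on }(\rho+\delta)K_0,\quad\text{for all }0<\delta\le\eps^{1/\kappa}.
\end{equation}
Then there is a solution $v$ of the MSS on a neighborhood of $\rho\overline{K_0}$ with $[v-\ell]\le\eps^{1/2}$, $|w|\le h^{1/2}$ on $\spt S$, and
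\[
\|\bar w\|_{L^1(\rho K_0)}\le h^{3/2},\qquad\int_{\rho K_0}\big((|w|-s)_+^2+\be^2+d\be+d^3\big)\le h^{2+\gamma}.
\]
\end{prop}

\begin{proof}
Put $\theta=\gamma_0/100$, $\kappa=\kappa_0/\theta$, and $h_*=h^{1-2\theta}<\eps$. Define
\[
H_0=\eps,\qquad H_{j+1}=\max\{H_j^{5/4},h_*\},\qquad\delta_j=H_j^{1/\kappa},
\]
and let $i\ge1$ be the first index with $H_i=h_*$.

Start with $v_0=\ell$. Suppose that $j<i$, that $v_j$ is defined on $(\rho+\delta_j)K_0$, and that $|y-v_j(x)|\le H_j$ on $\spt S$. Lemma \ref{step}(2) gives $v_{j+1}$ on $(\rho+\delta_j/2)K_0$ with
\[
[v_{j+1}-v_j]\le H_j^{1-\theta},\qquad|y-v_{j+1}(x)|\le H_j^{-\theta}(h+H_j^2+H_j^{3/2})\le H_{j+1}.
\]
For small $\eps_2$, we have $\sum_{j<i}H_j^{1-\theta}\le\eps^{1/2}$, and $\delta_{j+1}\le\delta_j/2$ whenever $j+1<i$. So the construction continues up to $v:=v_i$.

Since $H_{i-1}\le h_*^{4/5}$, the last step gives $\|\bar w\|_{L^1}\le H_{i-1}^{2-\theta}\le h^{3/2}$ and $\int(|w|-s)_+^2\le H_{i-1}^{3-\theta}\le h^{2.3}$. Finally, Lemma \ref{step}(1), with $H=h_*$, $\delta=\delta_i/2$, and $r=\rho+\delta$, bounds the remaining terms by $h_*^{2+\gamma_0-2\theta}\le h^{2+\gamma_0/2}$. We take $\gamma=\gamma_0/4$.
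\end{proof}

\subsection{A Carleman inequality}
A $C^3$ function $\varrho$ on a subset of $\BR^k$ is called \emph{admissible} if
\[
\tfrac12\le\varrho\le10,\qquad\tfrac12\le|D\varrho|\le2,\qquad\varrho\,\|D^2\varrho\|\le\tfrac1{100}|D\varrho|^2,\qquad\|D^3\varrho\|\le1.
\]

\begin{lem}[Carleman Inequality]\label{carleman}
In the setting of Section \ref{near}, let $\chi\ge0$ be a $C^1$ function supported at distance more than $20H$ from $\pl K$, and let $\varrho$ be admissible on $\spt\chi$. For $\tau\ge\tau_0(n)$, put $W=\varrho^{-2\tau}$. Then
\[
\int\chi Wd^2\le C\int|D\chi|\,W(\be+d^2)+C\tau\|\chi\|_{C^1}\big(\max_{\spt\chi}W\big)\CR.
\]
Here $C=C(n)$, the functions $\chi$, $D\chi$, and $W$ are evaluated at $\bar x$, and $\CR=\int_{\{\bar x\in\spt\chi\}}(\be^2+d\be+d^3)$.
\end{lem}

\begin{proof}
In this proof $\nabla$, $\dv$, and $\Delta$ are intrinsic to $M$. Put $b=\sB^TN$. For a function $f$ and a tangent field $X$ on $M$, both supported over $\spt\chi$, we claim that
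\begin{align}
\int\big(f|\sB|^2+b\cdot\nabla f\big)&=O\Big(\int|f|d^2+\|f\|_{C^1}\CR\Big),\label{outer}\\
\int\big(2b\cdot X+d^2\dv X\big)&=O\big(\|X\|_{C^1}\CR\big),\label{chain}\\
\int\big(\langle\sB^T\sB,\nabla X\rangle-\tfrac12|\sB|^2\dv X\big)&=O\Big(\int\big(|X|d|\sB|+(|X|+|\nabla X|)d^2\big)+\|X\|_{C^1}\CR\Big).\label{inner}
\end{align}
The first two follow by testing stationarity with $fN$ and $d^2X$, using \eqref{alg}, \eqref{divN}, and $d^2\sqrt\be\le d\be+d^3$.

For \eqref{inner}, test with $\hat X=(I-A_N)X$. If $n_0$ is normal to $M$, then $D\hat X[n_0]=-A_{n_0}X$. If $\xi$ is tangent to $M$, differentiate along a curve in $M$ with velocity $\xi$ on which $N$ is parallel. The Codazzi equation gives
\[
D\hat X[(I-A_N)\xi]=(I-A_N)\nabla_\xi X-(\nabla_XA)_N\xi+\mathrm{II}(\xi,\hat X).
\]
The two off-diagonal blocks of $D\hat X$ are therefore negative transposes of each other, up to $O(d|X|)$. Since $\tr(\nabla_XA)_N=0$, the tangential block has trace $\dv X+O(d^2|X|)$. Hence
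\[
\dv_S\hat X=\dv X-\langle\sG,\nabla X\rangle+O\big(|X|(d^2+d|\sB|)+\|X\|_{C^1}d\be\big).
\]
By \eqref{degree}, $\int\dv X=\int\be\dv X+O(\int d^2|\nabla X|)$. Together with \eqref{alg}, this proves \eqref{inner}.

Regard $\phi=-\log\varrho$ as a function on $M$, and put $\nu=\nabla\phi$. By admissibility and the smallness of $\eps_0$, the first three derivatives of $\phi$ are bounded, $|\nu|\ge c$, and
\[
\nabla^2\phi\ge\nu\otimes\nu-\tfrac1{20}|\nu|^2I.
\]
Set
\[
\lambda=\tfrac1{10}|\nu|^2,\qquad a=\tau|\nu|^2+\tfrac12\Delta\phi+\lambda,\qquad V=\tau(a-2\tau|\nu|^2)\nu+\tau(\nabla^2\phi)\nu.
\]
Use \eqref{inner} with $X=\chi W\nu$, \eqref{outer} with $f=\chi Wa$, and \eqref{chain} with $X=\chi WV$. Apart from terms containing $\nabla\chi$, the integrands on the left are $\chi W$ times, respectively,
\begin{align*}
&2\tau|\sB\nu|^2+\langle\sB^T\sB,\nabla^2\phi\rangle-(a-\lambda)|\sB|^2,\\
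&a|\sB|^2+4\tau^2|\nu|^2\,b\cdot\nu+2b\cdot V+O(d|\sB|),\\
&2b\cdot V+\big(-2\tau^3|\nu|^4+2\lambda\tau^2|\nu|^2+O(\tau)\big)d^2.
\end{align*}
Add the first two and subtract the third. Up to $O(d|\sB|+\tau d^2)$, the result is
\[
2\tau\big|\sB\nu+\tau|\nu|^2N\big|^2+\langle\sB^T\sB,\nabla^2\phi\rangle+\lambda|\sB|^2-2\lambda\tau^2|\nu|^2d^2\ \ge\ \tfrac1{20}|\nu|^2|\sB|^2+\tfrac3{10}\tau^2|\nu|^4d^2,
\]
where we used $|\sB\nu+\tau|\nu|^2N|^2+|\sB\nu|^2\ge\frac12\tau^2|\nu|^4d^2$.

For large $\tau$, this absorbs all errors of the form $\chi W\,O(d|\sB|+\tau d^2)$, including those on the right of \eqref{outer} and \eqref{inner}. The terms containing $\nabla\chi$ are at most $C|D\chi|W(\be+\tau^2d^2)$. The three test objects have $C^1$ norm at most $C\tau^3\|\chi\|_{C^1}\max_{\spt\chi}W$. Dividing by $\tau^2$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{UCP}}\label{blow}
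Suppose that Assumption \ref{A2} holds. After a dilation, we may assume that $|Dg|,|Du|\le\eps_0/2$ on the unit ball.

Let $x_j\in\Om\cap B_{1/4}$ with $t_j=t(x_j)\to0$, and let $\hat x_j$ be a point of $\gr g$ nearest to $x_j$. Translate $(\hat x_j,u(\hat x_j))$ to the origin, dilate by $1/t_j$, and rotate $\BR^k$ so that $x_j$ becomes $e_k$. We call the resulting currents $S_j$ the \emph{blow-ups at $x_j$} and denote their separations by $s_j$. The rescaled domains converge to $\BH=\{x_k>0\}$, and the rescaled distance functions converge to $x_k$ on $\BH$. Along a subsequence, $y-\ell(x)\to0$ on $\spt S_j$, uniformly over compact subsets of $\BH$, for a linear map $\ell$ with $|D\ell|\le\eps_0/2$.

\begin{lem}\label{blowup}
Let $\mu\ge1$, $10\le R\le\infty$, and $0<h_j\to0$. Suppose that $s_j\le h_j(x_k^\mu+o(1))$ locally uniformly in $\BH\cap B_R$. Let $A\subset\BH\cap B_{R/2}$ be compact, with $e_k\in A$. For large $j$, there are solutions $v_j$ of the MSS on a fixed convex neighborhood $K$ of $A$ such that $v_j\to\ell$ in $C^{3,1/2}(K)$ and the quantities associated with $S_j$ and $v_j$ satisfy
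\begin{gather}
\|\bar w\|_{L^1(K)}=O(h_j^{3/2}),\qquad\int_K(\be^2+d\be+d^3)=o(h_j^2),\label{b1}\\
\sup_{B_{x_k/8}(x)}d^2+x_k^{2-k}\int_{B_{x_k/8}(x)}\be\le Ch_j^2x_k^{2\mu}\quad\text{for all }x\in A,\label{b2}\\
s_j(e_k)^2\le C\int_{B_{1/4}(e_k)}d^2.\label{b3}
\end{gather}
The constant $C$ is independent of $A$ and $j$.
\end{lem}

\begin{proof}
Choose a smooth convex domain $K\subset\subset\BH\cap B_R$ containing the balls $B_{x_k/2}(x)$ for $x\in A$. Apply Proposition \ref{fit} to a translate of $K$, with $\rho=1$, $h=C(K,\mu)h_j$, and $\eps\to0$. This gives $v_j$ and \eqref{b1}. By Assumption \ref{A2}(2), for large $j$ and all $x\in A$,
\[
\int_{B_{x_k/4}(x)}|w|^2\le2\int_{B_{x_k/4}(x)}s_j^2+o(h_j^2)\le Ch_j^2x_k^{k+2\mu}.
\]
Now \eqref{b2} and \eqref{b3} follow from Lemma \ref{local}. If $x_k>8$, we first dilate to make the radius one, which preserves $[v_j]\le\eps_0$ for large $j$.
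\end{proof}

\begin{proof}[Proof of Theorem \ref{UCP}]
We may assume that $a:=s/t^{1+\beta}$ is bounded on $\Om$.

\emph{Step 1: the separation vanishes to infinite order.} We claim that, for every $\eta>0$,
\begin{equation}\label{gain}
a(x)\le\eta\sup_{\Om\cap B_{1000t(x)}(x)}a
\end{equation}
for all $x\in\Om\cap B_{1/4}$ with $t(x)$ sufficiently small.

Otherwise, blow up at points $x_j$ violating \eqref{gain} with $t_j\to0$. Let $h_j$ be $t_j^\beta$ times the supremum in \eqref{gain}. Lemma \ref{blowup} applies with $\mu=1+\beta$ and $R=999$, and $s_j(e_k)\ge\eta h_j$.

The function $\varrho=1+x_k+10^{-4}|x'|^2$ is admissible on $\BH\cap\{\varrho\le5\}\subset B_{201}$. For small $\delta$, let $\chi=\chi_1(\varrho)\chi_2(x_k/\delta)$. Here $\chi_1$ decreases from $1$ to $0$ on $[4,5]$, $\chi_2$ increases from $0$ to $1$ on $[1,2]$, and both are constant elsewhere. Take $A=\overline{B_{300}}\cap\{x_k\ge\delta/2\}$. By \eqref{b2} and Assumption \ref{A2}(2),
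\[
\int_{A\cap\{\sigma\le x_k\le2\sigma\}}(\be+d^2)\le Ch_j^2\sigma^{1+2\beta}\qquad\text{for all }\sigma>0.
\]
We have $\varrho<3$ near $\overline{B_{1/4}(e_k)}$ and $\varrho\ge1$ on $\BH$. So Lemma \ref{carleman}, \eqref{b1}, and \eqref{b3} give
\[
3^{-2\tau}\eta^2h_j^2\le C\big(4^{-2\tau}+\delta^{2\beta}\big)h_j^2+o(h_j^2),
\]
with $C$ independent of $\tau$ and $\delta$. Letting $j\to\infty$, then $\delta\to0$, and then $\tau\to\infty$ gives a contradiction.

For $p\in\gr g\cap B_{1/8}$ and small $r$, \eqref{gain} implies $\sup_{\Om\cap B_r(p)}a\le\eta\sup_{\Om\cap B_{1001r}(p)}a$. Since $\eta$ is arbitrary, iteration yields
\begin{equation}\label{infinite}
s\le C_l\,t^l\quad\text{on }\Om\cap B_{1/16},\quad\text{for every }l.
\end{equation}

\emph{Step 2: choice of a point and a frequency.} Define the regularized distance $\hat t$ by $x_k=\hat t+(\psi_{\hat t}*g)(x')$, where $\psi$ is a standard mollifier \cite{Lie85}. Since $Dg$ is continuous and vanishes at $0$,
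\[
\hat t/t\to1,\qquad D\hat t\to e_k,\qquad\hat t\,\|D^2\hat t\|+\hat t^{\,2}\|D^3\hat t\|\to0\qquad\text{as }x\to0\text{ in }\Om.
\]
Fix a small $r_0$ such that these quantities are within $10^{-4}$ of their limits on $\Om\cap B_{2r_0}$ and $s\le\hat t/3$ there. On the lens
\[
\mathcal O=\{x\in\Om\cap B_{2r_0}:\hat t<r_0^2-|x'|^2\}\subset B_{3r_0/2},
\]
define
\[
\sigma=\log\frac{r_0^2-|x'|^2}{\hat t},\qquad L=\log\frac{\hat t}s\in[1,\infty],\qquad\CG(\tau)=\sup_{\mathcal O}\Big(\sigma-\frac L\tau\Big).
\]
The function $\CG$ is nondecreasing, and $\CG(\tau)<\infty$ by \eqref{infinite}. If $\CG$ is bounded above by some $G_0$, then $L=\infty$ wherever $\sigma>G_0$, and so $s=0$ near the origin. We assume that $\CG(\tau)\to\infty$ and derive a contradiction.

There are then arbitrarily large $\tau=2^j$ such that
\[
\CG(\tau')+(\tau')^{-1/4}\le\CG(\tau)+\tau^{-1/4}\qquad\text{for }\tau'=1,2,4,\dots,\tau/2.
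\]
For each such $\tau$, choose $x_\tau\in\mathcal O$ with $\tau\sigma(x_\tau)-L(x_\tau)\ge\tau\CG(\tau)-1$. Then $\sigma(x_\tau)\ge\CG(\tau)\to\infty$. For $x\in\mathcal O$ and $\tau'$ as above, we have
\begin{equation}\label{Lbounds}
\begin{aligned}
L(x)&\ge L(x_\tau)-1+\tau\big(\sigma(x)-\sigma(x_\tau)\big),\\
L(x)&\ge\tau'\big(\sigma(x)-\CG(\tau')\big)\ge\tau'\Big(\sigma(x)-\sigma(x_\tau)+\tfrac17(\tau')^{-1/4}\Big).
\end{aligned}
\end{equation}

Translate $(x_\tau,u(x_\tau))$ to the origin and dilate by $1/\hat t(x_\tau)$. From now on $S$, $s$, and $x$ refer to these coordinates. For large $\tau$, the rescaled lens contains $B_{1/8}$. Over this ball, $S$ has bounded mass and lies within $o(1)$ of an affine graph of slope at most $\eps_0/2$.

Let $\varrho_1$ be the function $\exp(\sigma(x_\tau)-\sigma)$ in the new coordinates. Since $\sigma(x_\tau)\to\infty$, it differs from $\hat t/\hat t(x_\tau)$ by $o(1)$ in $C^3(B_{1/8})$. In particular $|\log\varrho_1|\le2|x|$. With $s_0=s(0)>0$, \eqref{Lbounds} gives
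\begin{gather}
s\le6s_0\varrho_1^\tau\quad\text{on }B_{1/8},\label{touch}\\
s\le2\exp\big(-c\min\{\tau^{3/4},r^{-3}\}\big)\quad\text{on }B_r,\quad\text{for }0<r\le\tfrac1{28}.\label{tiny}
\end{gather}
For \eqref{tiny}, take $\tau'$ to be the largest power of two not exceeding $\min\{\tau/2,(28r)^{-4}\}$. In particular $s_0\le2\exp(-c\tau^{3/4})$.

\emph{Step 3: the contradiction.} Put
\[
r=\tau^{-1/3},\qquad\rho=5r,\qquad h=6s_0\exp(4\tau\rho).
\]
Then $h\to0$ faster than any power of $1/\tau$. We apply Proposition \ref{fit} with $K_0=B_1$ and a small fixed $\eps$. For $\delta\le\rho$, condition \eqref{fithyp} follows from \eqref{touch}. For $\rho\le\delta\le\eps^{1/\kappa}$, \eqref{tiny} gives $s\le2\exp(-c\delta^{-2})\le\delta^{2\kappa}$ on $B_{2\delta}$. So for large $\tau$ we obtain a minimal graph over $B_\rho$.

The function $\varrho=\varrho_1\exp(|x|^2/1000)$ is admissible on $B_\rho$ for large $\tau$. On this ball, $W=\varrho^{-2\tau}$ satisfies
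\[
W(0)=1,\qquad W\le\exp(C\tau^{2/3}),\qquad Ws^2\le36s_0^2\exp(-\tau|x|^2/500).
\]
Moreover, $W$ varies by a bounded factor on balls of radius $3/\tau$, and $|w|\le h^{1/2}\le\eps_0/\tau$. Let $\chi=1$ on $B_{2r}$, with $\spt\chi\subset B_{3r}$ and $|D\chi|\le C/r$. Lemma \ref{local}, applied on balls of radius $1/\tau$, gives
\[
s_0^2\le C\tau^k\int\chi Wd^2,\qquad\int|D\chi|\,W(\be+d^2)\le C\tau^3\int_{B_{4r}\setminus B_r}W|w|^2.
\]
Combine these with Lemma \ref{carleman}, the inequality $|w|^2\le2s^2+2(|w|-s)_+^2$, and Proposition \ref{fit}. The result is
\[
s_0^2\le C\tau^{k+3}\Big(s_0^2\exp(-\tau^{1/3}/500)+s_0^{2+\gamma}\exp(C\tau^{2/3})\Big).
\]
Since $0<s_0\le2\exp(-c\tau^{3/4})$, this is impossible for large $\tau$.

\emph{Step 4: conclusion.} We return to the original coordinates. Since $s=0$ near the origin, $\spt S$ is the graph of a function $v$ there. For $x$ near the origin, apply Proposition \ref{fit} on $B_{t(x)/8}(x)$, dilated by $1/t(x)$, with $\ell$ the first-order Taylor polynomial of $u$ at $x$. Letting $h\to0$ shows that $v$ solves the MSS near $x$ and that $|Dv(x)-Du(x)|\le\eps^{1/2}$. By Assumption \ref{A2}(1), we may take $\eps\to0$ as $t(x)\to0$. Hence $v-u$, extended by zero across $\gr g$, is $C^1$. The constancy theorem gives $S=Q[[\gr v]]$.
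\end{proof}

\section{\textbf{Uniqueness of compactly supported calibrated currents}}

\subsection{Flat boundary points}
We begin with the linear algebra behind the first cousin principle and the intersecting planes lemma of \cite[Lemmas 4.1 and 4.2]{DL}. Let $\vph$ be a constant form of comass at most one, and let $\eta$ be a unit simple $(k-1)$-vector. Define $\nu\in\BR^n$ by
\begin{equation}\label{conormal}
\nu\cdot X=\vph(X\wedge\eta)\qquad\text{for all }X\in\BR^n.
\end{equation}
Then $\nu\perp\eta$ and $|\nu|\le1$. By the Cauchy--Schwarz inequality, $\eta$ lies in a calibrated plane if and only if $|\nu|=1$, and in that case $\nu\wedge\eta$ is the only such plane.

If $\nu\ne0$, let $V$ be the plane oriented by $\nu\wedge\eta$. Put $V^\pm=\{z\in V:\pm z\cdot\nu<0\}$ and
\[
\mathbf C_m=(Q+m)[[V^+]]+m[[V^-]].
\]
In this subsection and the next, $k\ge2$.

\begin{lem}\label{flat}
Let $S$ be calibrated in $\bB_1$ by a constant form $\vph$, with $\pl S=Q[[L]]$, where $Q\ge1$ and $L$ is the subspace oriented by $\eta$. Then $|\nu|=1$ and $S=\mathbf C_m+R$, where $m\ge0$ and $R$ is a calibrated cycle with $\CH^{k-1}(\spt R\cap L)=0$.
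\end{lem}

\begin{proof}
Suppose that no calibrated plane contains $L$. By compactness, the restriction of $P^\perp$ to $L$ has norm at least $c>0$ almost everywhere. For $q\in L\cap\bB_{1/2}$, the boundary term in \eqref{mono} vanishes, so
\[
\int_{\bB_{1/4}(q)}\frac{|P^\perp(z-q)|^2}{|z-q|^{k+2}}\,d\|S\|\le C.
\]
Integrate this in $q$. Let $z\in\bB_{1/10}$ have distance $\delta$ from $L$. On the disk in $L$ of radius $\delta$ centered at the point nearest to $z$, the integral of $|P^\perp(z-q)|^2$ is at least $c\delta^{k+1}$. Therefore $\int_{\bB_{1/10}}\dist(z,L)^{-1}\,d\|S\|<\infty$. The mass in $\bB_{1/10}$ within distance $\delta$ of $L$ is thus $o(\delta)$. Cutting off test forms near $L$ gives $\pl S=0$ in $\bB_{1/10}$, a contradiction. Hence $|\nu|=1$.

The current $\tilde S=S+Q[[V^-]]$ is now a calibrated cycle in $\bB_1$. By Theorem \ref{almgren}, the set $V'=V\cap\bB_1\setminus\sing(\tilde S)$ is connected. Consider the points of $V'$ near which $\spt\tilde S$ coincides with $V$. They form an open set containing $V'\cap V^-$, and this set is closed in $V'$ by analyticity. So it is all of $V'$. The multiplicity of $\tilde S$ on $V'$ is constant and at least $Q$; call it $Q+m$. Then $R=\tilde S-(Q+m)[[V]]$ is a calibrated cycle whose support misses $V'$.
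\end{proof}

\begin{prop}\label{flatpoints}
Let $S$ and $\Gm$ be as in Theorem \ref{BR}, with $\vph$ only assumed continuous. Every nonempty relatively open set $\Gm_0\subset\Gm$ contains a point with the following property. After a rigid motion and a dilation, the point is the origin, and there are $g,u$ as in Assumption \ref{A2} and $m\ge0$ such that, in a neighborhood of the origin,
\[
\Gm=\{(x,u(x)):x\in\gr g\},\qquad S=S^++S^-.
\]
Here $S^+$ satisfies Assumption \ref{A2} with $Q+m$ sheets. If $m=0$, then $S^-=0$. Otherwise $S^-$ satisfies the same assumption over $\{x_k<g(x')\}$ with $m$ sheets.
\end{prop}

\begin{proof}
For $q\in\Gm$, define $\nu_q$ by \eqref{conormal} using $\vph_q$ and $T_q\Gm$. It is continuous in $q$, and so are the corresponding $V_q$ and $\mathbf C_{q,m}$ wherever $\nu_q\ne0$. Let $S_{q,r}$ be the image of $S$ under $z\mapsto(z-q)/r$. Say that $m\ge0$ \emph{occurs} if $S_{q_j,r_j}\to\mathbf C_{q,m}$ in $\bB_1$, with locally bounded masses, for some $r_j\to0$ and $q_j\to q$ in $\Gm_0$.

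Consider any limit of such a sequence $S_{q_j,r_j}$ with locally bounded masses. By Lemma \ref{flat}, it has the form $\mathbf C_{q,m'}+R$. Recentering near a point of $T_q\Gm\setminus\spt R$ and reducing the radii by a fixed factor shows that $m'$ occurs. By Lemma \ref{density}, some integer therefore occurs. Let $m$ be the least one, realized by $p_j\to p$ and $\rho_j\to0$.

Let $\Gm_1\subset\Gm_0$ be a compact neighborhood of $p$ on which $\nu_q\ne0$. For $q\in\Gm_1$, put
\[
\CD(q,r)=\sup\Big\{\int f\,d\|S_{q,r}\|-\int f\,d\|\mathbf C_{q,m}\|\ :\ \operatorname{Lip}f\le1,\ f=0\text{ outside }\bB_1\Big\}.
\]
We claim that there are $\eta_0>0$ and a nondecreasing function $\omega$ with $\omega(0+)=0$ such that, for $q\in\Gm_1$ and small $r$,
\begin{equation}\label{persist}
\CD(q,r)\le\eta_0\quad\Longrightarrow\quad\CD(q,r')\le\omega(r)\ \text{ for all }r'\in[r/4,r/2].
\end{equation}
Indeed, suppose that $q_j\to q$, $r_j\to0$, and $\CD(q_j,r_j)\le\eta_0$. By the minimality of $m$, every subsequential limit of $S_{q_j,r_j}$ in $\bB_1$ equals $\mathbf C_{q,m}+R'$ for a calibrated cycle $R'$. The masses converge and add, so $\int(1-|z|)\,d\|R'\|\le\eta_0$. For small $\eta_0$, the lower density bound forces $R'=0$ in $\bB_{3/4}$. This proves \eqref{persist}.

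Fix $j$ so large that $\omega(\rho_j)\le\eta_0$ and $\CD(p_j,\rho_j/2)<\eta_0$. By continuity, $\CD(q,\rho_j/2)<\eta_0$ for all $q$ in a neighborhood $\Gm_2\subset\Gm_1$ of $p_j$. Iterating \eqref{persist}, we find that $\CD(q,r)\to0$ as $r\to0$, uniformly on $\Gm_2$. In particular $\|S\|(\bB_r(q))\le Cr^k$. The interior lower density bound then gives, uniformly for $q\in\Gm_2$,
\begin{equation}\label{haus}
\dist(z-q,\spt\mathbf C_{q,m})=o(|z-q|)\qquad\text{for }z\in\spt S.
\end{equation}

Choose coordinates with $p_j=0$ and $V_0^+=\BH\times\{0\}$. Near the origin, $\bp(\Gm)$ is the graph of a $C^1$ function $g$. The planes $V_q$ vary continuously and contain $T_q\Gm$. By Whitney's extension theorem, there is a $C^1$ function $u$ whose graph contains $\Gm$ near the origin and has tangent plane $V_q$ at each such $q\in\Gm$.

Let $z=(x,y)\in\spt S\setminus\Gm$ be close to the origin, and let $q\in\Gm$ be a nearest point. Since $z-q\perp T_q\Gm$, \eqref{haus} shows that $(z-q)/|z-q|=\pm\nu_q/|\nu_q|+o(1)$. Only the minus sign occurs if $m=0$. Hence $t(x)\ge\frac12|z-q|$ and $|y-u(x)|=o(t(x))$.

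In a small product of balls, $S$ therefore splits into two currents lying over the two sides of $\gr g$. They satisfy (1) and (2) of Assumption \ref{A2} after a dilation. Their projections have multiplicities $Q+m$ and $m$, because $S_{0,r}\to\mathbf C_{0,m}$.
\end{proof}

\subsection{Decay of the separation}
The H\"older continuity of the calibration is used only in the next proposition.

\begin{prop}\label{decay}
Suppose that $S$ satisfies Assumption \ref{A2} and is calibrated by a calibration $\vph$ of class $C^{0,\alpha}$ on a neighborhood of $\overline{\spt S}$. Then $s\le Ct^{1+\beta}$ near $0$ for some $\beta>0$.
\end{prop}

\begin{proof}
Normalize as in Section \ref{blow} and put $a=s/t$, so that $a\to0$ as $t\to0$. It suffices to find $R$ such that
\begin{equation}\label{half}
a(x)\le\frac12\max\Big\{\sup_{\Om\cap B_{Rt(x)}(x)}a,\ t(x)^{\alpha/2}\Big\}
\end{equation}
for all $x\in\Om\cap B_{1/4}$ with $t(x)$ small. Indeed, iteration on balls centered on $\gr g$, as in the derivation of \eqref{infinite}, then gives $a\le Ct^\beta$.

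Suppose that \eqref{half} fails for $R=j$ at a point $x_j$ with $t_j\le j^{-2}$. Let $h_j$ be the maximum on its right side, and blow up at $x_j$. Then $h_j\to0$, $s_j(e_k)\ge h_j/2$, and Lemma \ref{blowup} applies with $\mu=1$ and $R=\infty$. The rescaled calibrations $\vph_j$ satisfy $\vph_j-\vph_j(0)=O(t_j^\alpha)=O(h_j^2)$ on bounded sets. We may assume that $\vph_j(0)\to\vph_\infty$.

Let $\xi(Y)$ be the unit $k$-vector orienting the graph of a matrix $Y$. Put $\Phi_j(Y)=\vph_j(0)(\xi(Y))$ and $\Phi(Y)=\vph_\infty(\xi(Y))$. We work over compact subsets of the interior of a large compact set $A\subset\BH$, to be chosen last. There $d=O(h_j)$ and $\int\be=O(h_j^2)$. In particular $\Phi(D\ell)=1$.

\emph{Step 1: a first-order system.} At almost every good point $z$, the matrix $\sY$ maximizes $Y\mapsto\vph_j(z)(\xi(Y))$. Hence $D\Phi_j(\sY)=O(h_j^2)$. Writing $b_j=D\Phi_j(Dv_j)$, we get
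\begin{equation}\label{first}
b_j(x)+D^2\Phi_j(Dv_j(x))\big(\sY-Dv_j(x)\big)=O(\be+h_j^2).
\end{equation}
Multiply by $\zeta(x)J$ and integrate over the good points. By \eqref{lin} and \eqref{b1},
\[
\Big|\int\langle b_j,\zeta\rangle\,dx\Big|\le Ch_j^{3/2}\|\zeta\|_{C^1}.
\]
The $b_j$ are locally bounded in $C^l$ for every $l$. Take for $\zeta$ a mollifier at scale $\sigma$ whose moments of orders $1,\dots,l-1$ vanish. This gives $|b_j|\le Ch_j^{3/2}\sigma^{-k-1}+C_l\sigma^l$. Choosing $\sigma=h_j^{1/(4k+4)}$ and $l=5k+5$, we obtain $b_j=O(h_j^{5/4})$.

Put $Y=\sY-Dv_j(\bar x)$. Since $v_j\to\ell$ in $C^2$, equation \eqref{first} now gives
\begin{equation}\label{system}
|D^2\Phi(D\ell)Y|\le o(1)(|Y|+h_j)+C\be.
\end{equation}

\emph{Step 2: an improved Kato inequality.} The kernel of $D^2\Phi(D\ell)$ contains no matrix $Y_0$ of rank one. Indeed, for such a matrix we can write $\xi(D\ell+\lambda Y_0)=X(\lambda)\wedge\eta$, with $\eta$ fixed, $X(\lambda)\perp\eta$ a unit vector, and $X'(0)\ne0$. By \eqref{conormal}, $\Phi(D\ell+\lambda Y_0)=X(0)\cdot X(\lambda)$. The second derivative of this function at zero is $-|X'(0)|^2<0$.

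Let $\Pi_\infty$ be the projection onto $\gr\ell$, and define $\tilde Y$ by $\tilde Yz=\Pi_\infty^\perp(0,Y\bp\Pi_\infty z)$. The linear map $Y\mapsto\tilde Y$ preserves rank, and $\|\tilde Y\|<|\tilde Y|$ when the rank is at least two. By compactness, there is $c_0\in(0,\frac12)$, depending only on $\vph_\infty$ and $\ell$, such that
\[
\|\tilde Y\|^2\le(1-2c_0)|\tilde Y|^2+C|D^2\Phi(D\ell)Y|^2\qquad\text{for all }Y.
\]
At good points, $\sB=\tilde Y+o(1)|Y|+O(\be)$. So \eqref{system} and \eqref{alg} give, for large $j$,
\begin{equation}\label{kato}
\|\sG\|\le(1-c_0)\tr\sG+C\be^2+o(h_j^2).
\end{equation}
This also holds at the remaining points, since $\be>\eps_0$ there.

\emph{Step 3: a subharmonic power.} Define $p\in(0,\frac12)$ by $2(1-p)(1-c_0)=1$. For $\sigma>0$, put $f_j=(h_j^{-2}d^2+\sigma)^p$. By \eqref{alg}, \eqref{divN}, \eqref{kato}, and $|A_N|=o(h_j)$,
\begin{align*}
\Delta_{S_j}f_j&=\frac{2p}{h_j^2}\big(h_j^{-2}d^2+\sigma\big)^{p-1}\Big(\dv_{S_j}N-2(1-p)\frac{|PN|^2}{d^2+\sigma h_j^2}\Big)\\
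&\ge-C\sigma^{p-1}h_j^{-2}\big(\be^2+d\be+o(h_j^2)\big).
\end{align*}
The right side tends to zero in $L^1(\|S_j\|)$ by \eqref{b1}.

Let $V^+$ be the graph of $\ell$ over $\BH$. Let $0\le\zeta\in C_c^\infty(V^+)$, extended by composition with $\Pi_\infty$, and let $A$ contain a neighborhood of $\bp(\spt\zeta)$. Stationarity gives $\int f_j\Delta_{S_j}\zeta=\int\zeta\Delta_{S_j}f_j$. Over $A$, the $f_j$ are bounded and $\int|P-\Pi_\infty|\to0$. Therefore
\begin{equation}\label{subharm}
\liminf_{j\to\infty}\int f_j\,\Delta_{V^+}\zeta\,d\|S_j\|\ge0.
\end{equation}

Fix $0\le\psi\in C_c^\infty(V^+)$ with $\psi=1$ over $B_{1/2}(e_k)$. Let $\zeta_0\ge0$ be its Green potential in the half-plane $V^+$, so that $\Delta_{V^+}\zeta_0=-\psi$. By odd reflection, $\zeta_0\le Cx_k(1+|x|)^{-k}$ and $|D\zeta_0|\le C(1+|x|)^{-k}$. Let $\zeta$ be obtained by cutting $\zeta_0$ off on $\{\delta\le x_k\le2\delta\}$ and on $\{\delta^{-1}\le|x|\le2\delta^{-1}\}$. For small $\delta$,
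\[
\Delta_{V^+}\zeta=-\psi+\mathcal E,\qquad\int_{V^+}x_k^{2p}|\mathcal E|\,d\CH^k\le C(\delta^{2p}+\delta^{1-2p}).
\]

By \eqref{b2} and \eqref{b3}, we have $f_j\le Cx_k^{2p}+\sigma^p$ and $\int f_j\psi\,d\|S_j\|\ge c$ for large $j$, with $c,C>0$ independent of $A$ and $\sigma$. By \eqref{degree}, $\|S_j\|\to Q\CH^k\llcorner V^+$ over the interior of $A$. Thus \eqref{subharm} yields
\[
c\le Q\int_{V^+}(Cx_k^{2p}+\sigma^p)|\mathcal E|\,d\CH^k.
\]
Let $\sigma\to0$ and then $\delta\to0$. Since $0<2p<1$, this is a contradiction.
\end{proof}

\subsection{Proofs of Theorems \ref{BR} and \ref{UOPP}}

\begin{proof}[Proof of Theorem \ref{BR}]
The set of points with the stated property is open, so we need only find one in each nonempty relatively open $\Gm_0\subset\Gm$.

If $k\ge2$, take the point given by Proposition \ref{flatpoints}. Apply Proposition \ref{decay} and Theorem \ref{UCP} to $S^+$, and also to $S^-$ if $m\ge1$. Near the origin these currents are multiples of graphs that agree with $u$ to first order along $\gr g$. If $m=0$, we use the graph of $u$ on the lower side. The two graphs join to form the required $C^1$ disk.

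If $k=1$, then $\spt S\setminus\Gm$ is a union of disjoint line segments. Since the mass is locally finite, near $q\in\Gm$ it consists of finitely many segments ending at $q$. Each is calibrated by $\vph_q$, by continuity, and there is only one calibrated direction at $q$. The conclusion follows.
\end{proof}

The passage to uniqueness needs neither connectedness nor the existence of points with $m=0$. It gives a local statement, with no assumption of compact support.

\begin{prop}[Uniqueness up to Calibrated Cycles]\label{main}
Let $\vph$ be a locally H\"older continuous calibration on an open set $U\subset\BR^n$. Let $T$ and $T'$ be locally integral $k$-currents in $U$, calibrated by $\vph$, with $\pl T=\pl T'$. Suppose that $E=\spt\pl T$ satisfies Assumption \ref{A1}. Then
\[
T=T_0+R,\qquad T'=T_0+R',
\]
where $T_0$, $R$, and $R'$ are calibrated by $\vph$ and $\pl R=\pl R'=0$.
\end{prop}

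\begin{proof}
The current $T+T'$ is calibrated. Write $T$ and $T'$ with its orientation and with multiplicities $\theta,\theta'\ge0$. Let $T_0$ be the current with multiplicity $\min\{\theta,\theta'\}$, and put $R=T-T_0$ and $R'=T'-T_0$. These currents are locally integer rectifiable and calibrated. Moreover, $\pl R=\pl R'$, and the measures $\|R\|$ and $\|R'\|$ are mutually singular.

By the constancy theorem, $\theta$ and $\theta'$ are locally constant on the interior regular set of $T+T'$. Hence $\spt\pl R\subset E\cup\sing(T+T')$. Theorem \ref{almgren} and the support theorem, applied in $U\setminus E$, give $\spt\pl R\subset E$.

Suppose that $\pl R\ne0$. The locally compact set $\spt\pl R$ is covered by countably many compact sets, each of which is $\CH^{k-1}$-null or lies in a $C^1$ submanifold of dimension $k-1$. By Baire's theorem, one of them contains a nonempty relatively open subset of $\spt\pl R$. The support theorem excludes the null sets. So the constancy theorem gives an open set in which
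\[
\pl R=\pl R'=Q[[\Gm]],
\]
where $Q\ge1$ and $\Gm$ is a nonempty oriented $C^1$ submanifold.

Apply Theorem \ref{BR} there to $R+R'$. Near some point of $\Gm$,
\[
R+R'=(2Q+m)[[\Sm^+]]+m[[\Sm^-]].
\]
By the constancy theorem, $R=a[[\Sm^+]]+b[[\Sm^-]]$ near this point, with $a,b\ge0$ and $a-b=Q$. Thus $R$ has positive multiplicity on $\Sm^+$. The same is true of $R'$, which contradicts mutual singularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{UOPP}]
Every compactly supported integral $k$-cycle in $\BR^n$ is a boundary, so $\vph$ vanishes on it. As in \cite[Lemma 4.3]{DL},
\[
\BM(T')\le\BM(T)=T(\vph)=T'(\vph)\le\BM(T'),
\]
and $T'$ is calibrated by $\vph$. The cycles $R$ and $R'$ of Proposition \ref{main} have compact support. Therefore $\BM(R)=R(\vph)=0$, and likewise $R'=0$. Hence $T=T_0=T'$.
\end{proof}

\subsection{Sharpness of hypotheses}

\subsubsection{Regularity of the calibration}
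Theorem \ref{UOPP} fails for bounded measurable calibrations, as the four corners of a square show \cite[Example 4.7]{DL}. Theorem \ref{BR} fails for general area-minimizing currents, since two half-planes with the same oriented boundary can meet at an angle.

For continuous calibrations, uniqueness is proved in \cite[Theorem 4.6]{DL} when the boundary is connected, $C^{3,\alpha}$, and of multiplicity one. Theorem \ref{UOPP} and Proposition \ref{main} remain true for continuous $\vph$ if the submanifolds in Assumption \ref{A1} are $C^{3,\alpha}$. Indeed, for $k\ge2$, \cite[Theorem C]{FR} gives a dense open subset of such a boundary near which an area-minimizing current has one of two forms. Either it is supported in a single submanifold, or it is a positive combination of submanifolds with boundary $\Gm$ and distinct tangent half-planes. For a calibrated current, \eqref{conormal} allows only one such half-plane. This gives the conclusion of Theorem \ref{BR}, and the rest of the proof is unchanged. We do not know whether continuity of $\vph$ suffices for $C^1$ boundaries.

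\subsubsection{Compact support}
If the supports are not compact, one can add a calibrated cycle, such as a plane, without changing the boundary. Proposition \ref{main} shows that calibrated cycles are the only source of non-uniqueness among currents calibrated by the same form.

\subsubsection{Regularity of the boundary}
The boundary of any integral current is carried by countably many $C^1$ submanifolds up to a null set. Assumption \ref{A1} is stronger, because it concerns the whole support and requires the null set to be $\sigma$-compact. It does not cover all Lipschitz submanifolds, and for $2\le k\le n-2$ we leave that case open. Our argument needs an open piece of $C^1$ boundary. Cauchy data on a set of positive measure do not determine even a harmonic function in dimension three or higher \cite{BW90}.

\appendix
\section{\textbf{Arbitrary boundaries in codimension one}}

\begin{thm}
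If $k=n-1$ and $\vph$ is smooth, then Theorem \ref{UOPP} and Proposition \ref{main} hold without Assumption \ref{A1}.
\end{thm}

\begin{proof}
Define $R$ and $R'$ as in the proof of Proposition \ref{main}. We must show that $\pl R=0$. Write $\vph=\iota_{\mathbf v}(dz_1\wedge\dots\wedge dz_n)$ for a smooth vector field $\mathbf v$. On $\spt R\cup\spt R'$ we have $|\mathbf v|=1$, and almost every tangent plane is $\mathbf v^\perp$.

Let $X\perp\mathbf v$ be a smooth compactly supported field with flow $f_\lambda$. The cycle $Z=R-R'$ is tangent to $X$, so $Z(d\iota_X\omega+\iota_Xd\omega)=0$ for every test form $\omega$. By Cartan's formula, $(f_\lambda)_\#Z=Z$.

For small $\lambda$, the currents $(f_\lambda)_\#R$ and $(f_\lambda)_\#R'$ are mutually singular, and $\vph$ is positive on their orientations. So both $(f_\lambda)_\#R$ and $R$ equal the restriction of $Z$ to $\{\vph(\vec Z)>0\}$. Differentiating in $\lambda$, and using that $X$ is tangent to $R$, we get $\pl R(\iota_X\omega)=0$.

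Near a point of $\spt R$, choose a smooth frame $X_1,\dots,X_{n-1}$ of $\mathbf v^\perp$, and let $\vartheta^1,\dots,\vartheta^n$ be the coframe dual to $X_1,\dots,X_{n-1},\mathbf v$. Each monomial $\vartheta^I$ of degree $n-2$ omits some index $i\le n-1$, and then $\vartheta^I=\iota_{X_i}(\vartheta^i\wedge\vartheta^I)$. Hence $\pl R$ vanishes on all test forms supported near that point.
\end{proof}

\end{document}
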